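\documentclass[11pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Prob}[1]{\mathbb{P}\left[#1\right]}

\title{Hamilton Decompositions of Dirac Hypergraphs via Refined Absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $k\ge 4$, every large $n$-vertex $r$-regular $k$-uniform hypergraph with $k\mid r$ and minimum codegree at least $(1/2+o(1))n$ decomposes into tight Hamilton cycles, as conjectured by Cheng, Glock, and Lane. For $k=3$ the conjecture is false, and we show that the correct constant is $2/3$.
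\end{abstract}

\section{Introduction}

A \emph{$k$-graph} $G$ is a hypergraph whose edges all have $k$ vertices. A vertex $v$ is a \emph{neighbor} of a $(k-1)$-set $S$ if $S\cup\{v\}$ is an edge, and the \emph{minimum codegree} $\delta(G)$ is the least number of neighbors of a $(k-1)$-set. We call $G$ \emph{$r$-regular} if every vertex lies in exactly $r$ edges. A \emph{(tight) cycle} is a $k$-graph with more than $k$ vertices, ordered cyclically, whose edges are the sets of $k$ consecutive vertices. A \emph{Hamilton cycle} of $G$ is a spanning cycle, and a \emph{Hamilton decomposition} is a partition of the edges of $G$ into Hamilton cycles. Since cycles are $k$-regular, such a decomposition requires $G$ to be $r$-regular with $k\mid r$.

For graphs, Walecki showed in the nineteenth century that this condition suffices when $G$ is complete. K\"uhn and Osthus~\cite{KO} proved that it suffices for large $n$-vertex graphs of degree at least $(1/2+o(1))n$. Csaba, K\"uhn, Lo, Osthus, and Treglown~\cite{CKLOT} then obtained the exact bound conjectured by Nash-Williams. Thus the degree which forces one Hamilton cycle in Dirac's theorem already forces a whole decomposition.

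For hypergraphs, R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS} proved that $\delta(G)\ge(1/2+o(1))n$ forces one Hamilton cycle. Bailey and Stevens~\cite{BS} conjectured that complete $k$-graphs have Hamilton decompositions whenever the divisibility condition holds. Approximate decompositions of quasirandom hypergraphs were found by Frieze, Krivelevich, and Loh~\cite{FKL}, by Bal and Frieze~\cite{BF}, and by Ehard and Joos~\cite{EJ}. The result closest to ours is due to Joos, K\"uhn, and Sch\"ulke~\cite{JKS}: an $r$-regular $k$-graph with $\delta(G)\ge(1/2+o(1))n$ contains $(1-o(1))r/k$ edge-disjoint Hamilton cycles. Very recently, Cheng, Glock, and Lane~\cite{CGL} determined the asymptotic codegree threshold for decomposing a regular $k$-graph into perfect matchings. They proposed the following analogue for cycles.

\begin{conj}[Cheng, Glock, and Lane {\cite[Conjecture 47]{CGL}}]\label{conj:CGL}
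Let $k\ge2$ and $\gamma>0$, and let $n$ be sufficiently large. Every $n$-vertex $r$-regular $k$-graph $G$ with $k\mid r$ and $\delta(G)\ge(1/2+\gamma)n$ has a Hamilton decomposition.
\end{conj}

We settle Conjecture~\ref{conj:CGL} for every $k\ge 3$. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $k\ge3$ and $\gamma>0$, and let $n$ be sufficiently large. An $n$-vertex $r$-regular $k$-graph $G$ with $k\mid r$ has a Hamilton decomposition provided that
\[
\delta(G)\ge\begin{cases}(1/2+\gamma)n&\text{if }k\ge4,\\ (2/3+\gamma)n&\text{if }k=3.\end{cases}
\]
\end{thm}

The Bailey--Stevens conjecture for large $n$ is the special case in which $G$ is complete. Neither constant in Theorem~\ref{thm:main} can be lowered, so Conjecture~\ref{conj:CGL} holds if and only if $k\ne3$.

\begin{prop}\label{prop:sharp}
For every $k\ge3$ and infinitely many $n$, there is an $n$-vertex $r$-regular $k$-graph $G$ with $k\mid r$ and no Hamilton decomposition, such that $\delta(G)\ge n/2-k$ if $k\ge4$ and $\delta(G)\ge 2n/3-3$ if $k=3$.
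\end{prop}

The obstruction for $k=3$ was discovered by Piga and Sanhueza-Matamala~\cite{PS} in their work on decompositions into cycles that need not be spanning (see~\cite{LPS} for larger $k$). We only add the observation that it occurs in regular $3$-graphs.

Our proof uses the codegree hypothesis only through the following property.

\begin{definition}
Let $h=3$ if $k=3$, and let $h=2$ if $k\ge4$. An $n$-vertex $k$-graph is \emph{$\eta$-linked} if any $h$ sets of $k-1$ vertices, not necessarily distinct, have at least $\eta n$ common neighbors.
\end{definition}

For $k\ge4$ this is the ``$\eta$-intersecting'' condition under which the approximate result of~\cite{JKS} is proved. The $k$-graphs in Theorem~\ref{thm:main} are $\gamma$-linked, so it is enough to prove the next theorem, which also applies to $k$-graphs of small constant density.

\begin{thm}\label{thm:linked}
Let $k\ge3$ and $\eta>0$, and let $n$ be sufficiently large. Every $n$-vertex $\eta$-linked $r$-regular $k$-graph with $k\mid r$ has a Hamilton decomposition.
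\end{thm}

Several questions remain. We do not know the exact codegree thresholds, nor whether Theorem~\ref{thm:linked} holds when $\eta$ decays polynomially in $n$. It would also be interesting to describe all regular $3$-graphs with codegree between $(1/2+\gamma)n$ and $2n/3$ that have no Hamilton decomposition.

\section{Proof Overview}\label{s:overview}

We use the refined absorption method of Delcourt and Postle~\cite{DP}, in the form that Delcourt, Kelly, and Postle~\cite{DKP} developed to bound the threshold for Steiner systems. The idea of~\cite{DKP} is to begin with a \emph{template}: a family of bounded pieces, with each edge in boundedly many of them, from which every possible leftover can be assembled. The template need not have the property one is after. That property is supplied by attaching to each piece a private \emph{booster}, a gadget with two decompositions. The boosters are placed at random, conditioned on being disjoint, and the resulting distribution is still spread.

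In~\cite{DKP} the boosters supply randomness. Here they convert bounded pieces into segments of spanning cycles.

\subsection{Refined Absorption for Hamilton Cycles}

A \emph{walk} is a sequence of at least $k$ vertices in which any $k$ consecutive terms form an edge. Its \emph{ends} are its first and last ordered $(k-1)$-tuples, and it is \emph{closed} if they are equal. A \emph{path} is a walk without repeated vertices, and a \emph{path system} is a set of vertex-disjoint paths.

\begin{definition}[Strand]
Two path systems are \emph{interchangeable} if they have the same vertex set and their paths can be paired so that paired paths have the same first end and the same last end. A \emph{strand} is a collection of pairwise interchangeable path systems, called its \emph{states}.
\end{definition}

Suppose the paths of one state are segments of a Hamilton cycle. Substituting any other state gives another Hamilton cycle, and no edge outside these segments changes.

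\begin{definition}[Omni-Absorber]
Let $L_0\subseteq X$ be $k$-graphs. An \emph{omni-absorber} for $(X,L_0)$ is a $k$-graph $A$, edge-disjoint from $X$, together with a list of strands having the following property. For every $L\subseteq X$ with the same vertex degrees as $L_0$, one can choose a state of each strand so that the chosen paths decompose $A\cup L$.
\end{definition}

We refer to the $r/k$ cycles under construction as \emph{colors}. The proof runs as follows.
\begin{enumerate}
\item[(1)] Reserve a sparse random $X\subseteq G$, and construct an omni-absorber for $(X,L_0)$ with a suitable $L_0$.
\item[(2)] Distribute the strands among the colors, and join those of each color into one path.
\item[(3)] Use nibble to cover most remaining edges, and most remaining vertices of each color, by long paths.
\item[(4)] Use edges of $X$ to complete each color to a Hamilton cycle, covering all edges outside $X$.
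\item[(5)] Change the states of the strands so that they cover exactly the unused part of $X$.
\end{enumerate}

\subsection{Building the Omni-Absorber}

The omni-absorbers of~\cite{DP} are made of cliques, which our host need not contain, so we build a different template. It splits each leftover into bounded pieces whose degrees are divisible by $k$. A piece with degree $jk$ at $v$ has to account for $j$ visits to $v$. We therefore create \emph{tokens}, which are strands that visit $v$ in exactly one of several places. A booster then trades the edges of a piece against the visits of its tokens.

The main difficulty is to find boosters when only two $(k-1)$-sets are guaranteed a common neighbor. As in the absorber constructions of Keevash~\cite{Kee} and of Delcourt, Kelly, and Postle~\cite{DKPabs}, we first solve the problem over the integers and then remove repetitions. The integral problem is the only place where $k=3$ behaves differently.

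\subsection{Outline of Paper}

Section~\ref{s:prelim} contains notation and tools. In Section~\ref{s:omni} we construct omni-absorbers, assuming the existence of boosters, which is proved in Section~\ref{s:boosters}. Section~\ref{s:nibble} carries out the nibble. We prove Theorem~\ref{thm:linked} in Section~\ref{s:main} and Proposition~\ref{prop:sharp} in Section~\ref{s:sharp}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Until Section~\ref{s:sharp}, we fix $k\ge3$ and $\eta>0$, and $G$ is an $\eta$-linked $k$-graph on $V=[n]$ with $n$ large. Implicit constants depend only on $k$, $\eta$, and any subscripts shown. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$.

We identify a $k$-graph with its edge set and write $vS$ for $S\cup\{v\}$. The \emph{link} of $v$ consists of the $(k-1)$-sets $S$ for which $vS$ is an edge. For a function $z$ on edges, let $d_z(v)=\sum_{e\ni v}z(e)$. A $k$-graph is \emph{divisible} if all its degrees are multiples of $k$.

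A multiset of subsets of $V$ is \emph{$\theta$-sparse} if every $I\subseteq V$ with $|I|\le k-1$ lies in at most $\theta n^{k-|I|}$ of its members. When all members have size at least $k-1$, it suffices to check this for $|I|=k-1$.

\subsection{Blow-ups and Connectors}

Let $\Gamma$ be a $j$-graph with $2\le j\le k$, and let $U\subseteq V(\Gamma)$. We call $(\Gamma,U)$ \emph{extendable} if $|U|\ge3j$ and any $h$ sets of $j-1$ vertices have a common neighbor in $U$. The following connectivity argument is known for intersecting hypergraphs (see Joos and K\"uhn~\cite{JK}).

\begin{lem}\label{lem:walk}
If $(\Gamma,U)$ is extendable and $s,s'$ are ordered $(j-1)$-sets, then $\Gamma$ has a walk $s\,u_1\dots u_b\,s'$ with $b\ge k$ and $u_1,\dots,u_b\in U$.
\end{lem}
\begin{proof}
Extend $s$ forwards and $s'$ backwards by $k$ vertices of $U$ each. It remains to join two ordered $(j-1)$-subsets of $U$. Since $|U|\ge3j$, we can pass from one to the other by changing one entry at a time. To change $T_1xT_2$ into $T_1x'T_2$, take a common neighbor $y\in U$ of these two sets and use the walk
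\begin{equation}\label{eq:step}
T_1\,x\,T_2\;y\;T_1\,x'\,T_2.\qedhere
\end{equation}
\end{proof}

Let $\Gamma^\infty$ be obtained from $\Gamma$ by replacing each vertex of $U$ with a class of infinitely many \emph{clones}. A set is an edge of $\Gamma^\infty$ if it projects bijectively onto an edge of $\Gamma$. The next lemma combines sampling with the counting argument of Erd\H{o}s~\cite{Erd}, in the spirit of Lang~\cite{Lang}.

\begin{lem}\label{lem:blowup}
For every $\rho$ there is $M$, and for every $s$ there is then $\xi>0$, such that the following holds. For each $R\subseteq V$ with $|R|\le\rho$, there is an extendable pair $(\Gamma,U)$ in which $\Gamma$ is a $k$-graph on $R\sqcup U$, $|U|=M$, and $\Gamma[R]=G[R]$. Moreover, every subgraph of $\Gamma^\infty$ on $R$ and $b\le s$ clones has at least $\xi n^b$ embeddings in $G$ that fix $R$ pointwise.
\end{lem}
\begin{proof}
Choose $u_1,\dots,u_M\in V$ independently and uniformly. With probability $1-o(1)$ they are distinct and avoid $R$. Fix $h$ sets of size $k-1$ formed from $R$ and the $u_i$, and expose the $u_i$ they involve. Each other $u_i$ is a common neighbor with probability at least $\eta$. For large $M\ge3k$ we have $(\rho+M)^{hk}(1-\eta)^{M-hk}<1/4$. Hence at least half of all $M$-tuples induce, together with $R$, an extendable pair. Some $\xi_0n^M$ of these tuples induce the same labeled $\Gamma$, where $\xi_0=\xi_0(k,\rho,M)>0$.

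By $M$ applications of Jensen's inequality, there are at least $\xi_0^{s^M}n^{Ms}$ arrays in $V^{M\times s}$ in which every choice of one entry per row is such a tuple. All but $o(n^{Ms})$ of these arrays have distinct entries. Each of those embeds the blow-up with $s$ clones per class. Restricting to $b$ clones proves the lemma.
\end{proof}

Up to relabeling, only boundedly many pairs $(\Gamma,U)$ arise for a given $\rho$. So if a finite structure rooted at $R$ can be built in every such $\Gamma^\infty$, then its number $b$ of clones may be taken to be $O_\rho(1)$, and $G$ contains $\Omega_\rho(n^b)$ copies of it. For example, lifting the walk of Lemma~\ref{lem:walk} to distinct clones gives the following.

\begin{cor}\label{cor:connect}
There is $m_0=O(1)$ such that for all ordered $(k-1)$-sets $s,s'$ of $G$, there are $b\in[k,m_0]$ and at least $n^b/m_0$ walks $s\,u_1\dots u_b\,s'$ in which the $u_i$ are distinct and lie outside $s\cup s'$.
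\end{cor}

We call these walks \emph{connectors}. A connector from $x_2\dots x_k$ to $x_1\dots x_{k-1}$ extends an edge $x_1\dots x_k$ to a cycle.

We also use the vertex absorbers of~\cite{RRS}. A \emph{$v$-slot} is a sequence $x_1\dots x_{2k-2}$ for which both
\[
x_1\dots x_{2k-2}\quad\text{(the \emph{empty} form)}\qquad\text{and}\qquad x_1\dots x_{k-1}\,v\,x_k\dots x_{2k-2}\quad\text{(the \emph{full} form)}
\]
are paths. The two forms are edge-disjoint and have the same ends. Their degrees agree except at $v$, where the full form has degree $k$. Every $v$ has $\Omega(n^{2k-2})$ slots, because when the $x_i$ are chosen in order, each must be a neighbor of at most two $(k-1)$-sets.

\subsection{The Local Lemma Distribution}

We need a version of the Lov\'asz Local Lemma that controls the conditional distribution (compare~\cite{HSS,DKP}). We include the standard inductive proof.

\begin{lem}\label{lem:LLL}
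Let $Y_1,\dots,Y_N$ be independent random sets of size at most $m$ with $\sum_i\Prob{x\in Y_i}\le 1/(4m)$ for every $x$. Then the event $D$ that they are pairwise disjoint has positive probability. Moreover, $\Prob{E\mid D}\le2^q\,\Prob{E}$ for every event $E$ determined by $q$ of the sets.
\end{lem}
\begin{proof}
Let $P(I)$ be the probability that the $Y_i$ with $i\in I$ are pairwise disjoint. We show by induction on $|I|$ that $P(I)\ge P(I-i)/2$ for $i\in I$. Indeed, $\sum_{j\ne i}\Prob{Y_i\cap Y_j\neq\emptyset}\le1/4$, so
\[
P(I-i)-P(I)\le\sum_{j\in I-i}\Prob{Y_i\cap Y_j\ne\emptyset}P(I-i-j)\le P(I-i)/2.
\]
If $E$ is determined by the sets indexed by $J$, then $\Prob{E\cap D}\le\Prob{E}P([N]\setminus J)\le2^{|J|}\Prob{E}\Prob{D}$.
\end{proof}

\subsection{Matchings}

Finally, we quote two results. The first is due to Montgomery~\cite{Mon}.

\begin{lem}\label{lem:RMBG}
For all sufficiently large $m$, there is a bipartite graph of maximum degree at most $100$ with parts $T$ and $Y\sqcup Z$, where $|T|=3m$ and $|Y|=|Z|=2m$, such that for every $m$-set $Z'\subseteq Z$ there is a perfect matching between $T$ and $Y\cup Z'$.
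\end{lem}

The second is the matching theorem of Ehard, Glock, and Joos~\cite{EGJ}, in a special case of the weighted form given in~\cite[Corollary 3.6]{JKS}. The \emph{load} of a vertex, or of a pair of vertices, is the total weight of the edges containing it.

\begin{thm}\label{thm:EGJ}
Let $1/N\ll\sigma,1/q$. Suppose the edges of a $q$-graph have weights $\omega(e)\in[1/N,1]$ of total at most $N$, every vertex has load at most $1$, and every pair has load at most $N^{-\sigma}$. Given at most $N$ sets $E$ of edges, each with $\omega(E)\ge N^\sigma$, there is a matching containing $(1\pm o(1))\omega(E)$ edges of each of them.
\end{thm}

\section{Omni-Absorber Theorem}\label{s:omni}

This section is devoted to the following theorem.

\begin{thm}[Omni-Absorber Theorem]\label{thm:omni}
Let $1/n\ll\theta\ll\eta,1/k$. If $L_0\subseteq X\subseteq G$ and $X$ is $\theta$-sparse, then $(X,L_0)$ has an $O(\theta)$-sparse omni-absorber $A\subseteq G$ whose strands have $O(1)$ vertices each.
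\end{thm}

\subsection{Boosters}

A \emph{signed graph} $z=z^+-z^-$ is a pair of edge-disjoint $k$-graphs, viewed as a function with values in $\{0,\pm1\}$. It is \emph{balanced} if $d_z=0$. We write $V(z)$ for the set of vertices in its edges.

\begin{definition}[Booster]
A \emph{booster} for $z$ is a $k$-graph $B$, edge-disjoint from $z^+\cup z^-$, together with a list of strands with states $\cP_i^+$ and $\cP_i^-$. We require that the paths of the $\cP_i^+$ decompose $B\cup z^+$ and that the paths of the $\cP_i^-$ decompose $B\cup z^-$.
\end{definition}

\begin{lem}\label{lem:booster}
Every nonzero balanced signed graph $z$ in $G$ with at most $m$ edges has a booster $B$, with $b=O_m(1)$ vertices outside $V(z)$, such that
\begin{enumerate}
\item[(i)] every edge of $B$ has a vertex outside $V(z)$ and meets $V(z)$ in a subset of an edge of $z$, and
\item[(ii)] $B$ has $\Omega_m(n^b)$ embeddings in $G$ that fix $V(z)$ pointwise.
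\end{enumerate}
\end{lem}

Lemma~\ref{lem:booster} is proved in Section~\ref{s:boosters}.

\subsection{Spread Embedding}

The next lemma adapts the spread clique embedding of~\cite{DKP}. An \emph{$m$-request} consists of the following data.
\begin{itemize}
\item A $k$-graph $F$ on at most $m$ vertices. Some of them, the \emph{roots}, lie in $V$, and the other $b$ are \emph{new}.
\item At most $m$ sets of roots, called \emph{anchors}. Every edge of $F$ must contain a new vertex and have all its roots in one anchor.
\item A set of at least $n^b/m$ \emph{allowed} embeddings of $F$ in $G$ that fix the roots.
\end{itemize}
For some bounded $m$, each of the following is an $m$-request: a connector (anchored at its ends), the extension of an edge to a cycle (anchored at that edge), a $v$-slot (anchored at $\{v\}$), and a booster for a bounded $z$ (anchored at the edges of $z$).

\begin{lem}\label{lem:embed}
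Let $1/n\ll\theta\ll1/m,1/k$. Consider a $\theta$-sparse $k$-graph $Z$ and a list of $m$-requests whose anchors together form a $\theta$-sparse multiset. Some requests may carry a label. Suppose each label is carried by at most $\theta n$ requests and comes with at most $\theta n$ forbidden vertices. Then one can choose an allowed embedding for each request so that
\begin{enumerate}
\item[(i)] the images are edge-disjoint from each other and from $Z$,
\item[(ii)] the new vertices of the requests with a given label have distinct images, none forbidden for that label, and
\item[(iii)] the union of the images is $O_m(\theta)$-sparse.
\end{enumerate}
\end{lem}
\begin{proof}
For each request, discard the $O_m(\theta n^b)$ embeddings that use an edge of $Z$ or send a new vertex to a forbidden one. Choose one of the remaining embeddings uniformly, independently for different requests. Any $j$ new vertices of a request have prescribed images with probability $O_m(n^{-j})$.

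Let $J\subseteq V$ with $|J|\le k$. If $J$ lies in an edge of an image, then some $I\subseteq J$ with $|I|\le k-1$ lies in an anchor of that request, and $J\setminus I$ consists of images of new vertices. So the expected number of requests for which this happens is at most
\begin{equation}\label{eq:load}
\sum_{I}\theta n^{k-|I|}\cdot O_m\big(n^{-|J\setminus I|}\big)=O_m\big(\theta n^{k-|J|}\big).
\end{equation}
To each request associate the set consisting of the edges of its image and, if it has label $c$, the pairs $(c,v)$ with $v$ the image of a new vertex. By~\eqref{eq:load} and the bound on labels, every element lies in $O_m(\theta)$ of these sets in expectation. Lemma~\ref{lem:LLL} therefore applies, and conditioning on disjointness gives (i) and (ii).

Now let $|J|=k-1$, and let $\mu=\Theta_m(\theta n)$ be the bound in~\eqref{eq:load}. By Lemma~\ref{lem:LLL}, the conditional probability that at least $q$ images have an edge containing $J$ is at most $(2\mu)^q/q!$. This is exponentially small in $n$ for $q=\lceil20\mu\rceil$. A union bound over $J$ gives (iii).
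\end{proof}

In the rest of this section we apply Lemma~\ref{lem:embed} a bounded number of times. Each time, $Z$ consists of $X$ and all edges chosen earlier, so the total remains $O(\theta)$-sparse.

\subsection{The Template}

Our template is an analogue, for vertex degrees modulo $k$, of the refiners of~\cite{DP}.

\begin{lem}\label{lem:template}
Let $1/n\ll\theta\ll\eta,1/k$, and let $X\subseteq G$ be $\theta$-sparse. There are an $O(\theta)$-sparse $A_0\subseteq G\setminus X$ and a family of subgraphs of $X\cup A_0$, called \emph{bags}, with the following properties. Each bag has $O(1)$ edges, and each edge is in at most two bags. For every divisible $L\subseteq X$, the $k$-graph $L\cup A_0$ can be partitioned into divisible (possibly empty) subgraphs, one from each bag.
\end{lem}
\begin{proof}
We compute degree vectors in $\Z_k^V$. Let $S$ lie in the links of distinct vertices $u$ and $v$, and let $C_u\ni uS$ and $C_v\ni vS$ be edge-disjoint cycles. Then $C_u\cup C_v$ is divisible, and its subgraph $\{uS\}\cup(C_v\setminus\{vS\})$ has degree vector $\one_u-\one_v$. A \emph{$(u,v)$-wire} is an edge-disjoint union of $k-1$ such pairs of cycles. For each $a\in\Z_k$, it splits into two parts with degree vectors $\pm a(\one_u-\one_v)$.

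Create a \emph{node} for each edge of $X$ and for each pair of vertices, and join nodes by wires as follows.
\begin{itemize}
\item For each pair $\{i,j\}$, list the node $\{i,j\}$ and the edges of $X$ containing it. Join consecutive nodes of the list by $(i,j)$-wires.
\item For $i<j-1$, join $\{i,j\}$ to $\{i,j-1\}$ by an $(i,j-1)$-wire, and to $\{i+1,j\}$ by a $(j-1,j)$-wire.
\end{itemize}
Each node meets $O(1)$ wires. Each vertex plays the role of $u$ or $v$ in $O(\theta n^{k-1}+n)=O(\theta n^{k-1})$ wires, as $k\ge3$. We can thus embed all wires by two applications of Lemma~\ref{lem:embed}. The first chooses the edges $uS$ and $vS$, with anchors $\{u\}$ and $\{v\}$, and the second extends them to cycles. Let $A_0$ be the union of the wires. The bag of a node consists of its wires, together with the node itself if it is an edge of $X$.

Let $L\subseteq X$ be divisible. Give each node $e\in L$ the \emph{charge} $\sum_{v\in e}\one_v$, and give the other nodes charge zero. By splitting a $(u,v)$-wire between its two nodes, we can realize any net transfer of a multiple of $\one_u-\one_v$ between them. It therefore suffices to cancel all charges by such transfers.

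For any $u\in e$, the charge of $e\in L$ equals $\sum_{v\in e}(\one_v-\one_u)$. So we can move all charge to the pairs, leaving a multiple of $\one_i-\one_j$ at $\{i,j\}$. Now treat the pairs with $i<j-1$ in decreasing order of $j-i$. If $\{i,j\}$ has charge $a(\one_i-\one_j)$, send $a(\one_i-\one_{j-1})$ to $\{i,j-1\}$, and send $a(\one_{j-1}-\one_j)$ along $\{i+1,j\},\{i+2,j\},\dots$ to $\{j-1,j\}$. In the end only the nodes $\{j-1,j\}$ carry charge, say $a_j(\one_{j-1}-\one_j)$. These charges sum to $d_L=0$. Inspecting the coordinates $1,2,\dots$ in turn shows that every $a_j$ is zero.
\end{proof}

\subsection{Proof of the Omni-Absorber Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:omni}]
Call $L\subseteq X$ \emph{admissible} if $d_L=d_{L_0}$. Use Lemma~\ref{lem:embed} to extend each edge of $L_0$ to a cycle, and let $C$ be the set of added edges. Then $L\cup C$ is divisible for every admissible $L$. Apply Lemma~\ref{lem:template} to $X\cup C$, and put $A_1=C\cup A_0$.

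\emph{Pieces and demands.} A \emph{piece} is a nonempty divisible subgraph of a bag, so each edge is in $O(1)$ pieces. For every piece $P$ and vertex $v$, create $d_P(v)/k$ \emph{demands} of $P$ at $v$. Given an admissible $L$, Lemma~\ref{lem:template} partitions $L\cup A_1$ into pieces. We call these pieces and their demands \emph{active}. The number of active demands at $v$ is $D_v=d_{L_0\cup A_1}(v)/k$, whatever $L$ is.

\emph{Tokens.} Choose $m=\Theta(\theta n^{k-1})$ so that every vertex has at most $m$ demands. For each $v$, take a copy of the graph in Lemma~\ref{lem:RMBG}. Call the elements of $T$ \emph{tokens} at $v$, and identify the demands at $v$ with distinct elements of $Z$. Declare the elements of $Y$, and $m-D_v$ further elements of $Z$, to be \emph{dummies}. For every admissible $L$, the active demands at $v$ together with the dummies can be matched perfectly to $T$.

For each dummy, embed a cycle through $v$ by choosing an edge at $v$ and then extending it. Regard this cycle as an additional piece that is always active. It has one demand at each of its vertices. Its demand at $v$ is the dummy, and each of its other demands receives a new token adjacent to nothing else. Now, for every admissible $L$, there is a perfect matching between the active demands and all the tokens.

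\emph{Slots.} A \emph{plan} is a piece together with an assignment of distinct adjacent tokens to its demands. Each piece has $O(1)$ plans. Each token occurs in $O(1)$ plans, and in at least one since $L_0$ is admissible. For each plan and each of its tokens, say at $v$, embed a $v$-slot. There are $O(\theta n^{k-1})$ such requests at each vertex. Using tokens as labels in Lemma~\ref{lem:embed}, we make the slots of each token vertex-disjoint. Each token then defines a strand, in whose states one of its slots is full and the others are empty.

\emph{Boosters.} For a plan $\pi$ with piece $P$, let $E_\pi$ and $F_\pi$ be the unions of the empty forms and of the full forms of its slots. Since $\pi$ has $d_P(v)/k$ tokens at each $v$, the signed graph
\[
z_\pi=(P\cup E_\pi)-F_\pi
\]
is balanced. It has $O(1)$ edges, and every edge is in $O(1)$ of the $z_\pi$. By Lemmas~\ref{lem:booster} and~\ref{lem:embed}, we can embed a private booster $B_\pi$ for each $z_\pi$.

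Let $A$ be the union of $A_1$, the dummy cycles, and all the $E_\pi\cup F_\pi\cup B_\pi$. Its strands are those of the tokens and of the boosters. Let $L$ be admissible. The perfect matching above selects one plan for each active piece, and each token occurs in exactly one selected plan. If $\pi$ is selected, make its slots full and let its booster cover $B_\pi\cup P\cup E_\pi$. Otherwise make its slots empty and let its booster cover $B_\pi\cup F_\pi$. In both cases $E_\pi\cup F_\pi\cup B_\pi$ is covered exactly once. The active pieces partition the remaining edges of $A\cup L$, so the chosen states decompose $A\cup L$.
\end{proof}

\section{Construction of Boosters}\label{s:boosters}

\subsection{Integral Boosters}

For a walk $W$, let $[W]$ be the vector that counts how often $W$ traverses each edge.

\begin{lem}\label{lem:lattice}
Let $\Gamma$ be a $k$-graph such that $(\Gamma,V(\Gamma))$ is extendable, and let $z\in\Z^{\Gamma}$ satisfy $d_z=0$. Then $z=[W^+]-[W^-]$ for two walks that have at least $2k$ terms, have the same ends, and visit each vertex equally often.
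\end{lem}
\begin{proof}
Let $\Lambda\le\Z^\Gamma$ be generated by the vectors of closed walks, and let $f\colon\Z^\Gamma\to\Z^\Gamma/\Lambda$ be the quotient map. Walking once around an edge $e$ shows that $kf(e)=0$. Fix an ordered $(k-1)$-set $s_0$, and put $\varphi(s)=f([W])$, where $W$ is a walk from $s_0$ to $s$. By Lemma~\ref{lem:walk} such a walk exists, and so does a walk back to $s_0$. Hence $\varphi$ is well defined, and
\begin{equation}\label{eq:potential}
f([W])=\varphi(s')-\varphi(s)\quad\text{for every walk $W$ from $s$ to $s'$.}
\end{equation}
We claim that there are $g\colon V(\Gamma)\to\Z^\Gamma/\Lambda$ and a constant $\kappa$ such that
\begin{equation}\label{eq:additive}
f(e)=\kappa+\sum_{x\in e}g(x)\quad\text{for every }e\in\Gamma.
\end{equation}

\emph{Suppose $k\ge4$.} Let $T$ be a $(k-2)$-set, let $x,x'\notin T$, and let $y$ be a common neighbor of $xT$ and $x'T$. Put $\partial(x,x';T)=f(xyT)-f(x'yT)$. Order $T$ as $T_1T_2$ with $|T_1|=i-1$. The walk~\eqref{eq:step} traverses $xyT$ exactly $i$ times and $x'yT$ exactly $k-i$ times. Thus
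\begin{equation}\label{eq:derivative}
\varphi(T_1x'T_2)-\varphi(T_1xT_2)=i\cdot\partial(x,x';T).
\end{equation}
The case $i=1$ shows that $\partial(x,x';T)$ does not depend on $y$.

Take a $(k-3)$-set $Q$ and distinct $x,x',w,w'\notin Q$. Order $xwQ$ with $x$ in position $i$ and $w$ in position $1$. We may replace $x$ by $x'$ and $w$ by $w'$ in either order. Computing the change in $\varphi$ both ways using~\eqref{eq:derivative} gives
\[
i\cdot\big(\partial(x,x';wQ)-\partial(x,x';w'Q)\big)=\partial(w,w';xQ)-\partial(w,w';x'Q).
\]
Since $k-1\ge3$, this holds for both $i=2$ and $i=3$. Subtracting yields $\partial(x,x';wQ)=\partial(x,x';w'Q)$. Therefore $\partial(x,x')=\partial(x,x';T)$ does not depend on $T$ either. By~\eqref{eq:derivative} with $i=1$ we have $\partial(x,x')+\partial(x',x'')=\partial(x,x'')$, so $\partial(x,x')=g(x)-g(x')$ for some $g$. Consequently $f(e)-\sum_{x\in e}g(x)$ takes the same value on edges that share $k-1$ vertices. It is constant by Lemma~\ref{lem:walk}.

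\emph{Suppose $k=3$}, so that $\Z^\Gamma/\Lambda$ is annihilated by $3$. For an edge $xyw$, \eqref{eq:potential} gives
\[
\varphi(yw)-\varphi(xy)=f(xyw)=\varphi(yx)-\varphi(wy).
\]
Hence $\varphi(xy)+\varphi(yx)$ is unchanged along walks, and so equals a constant $\lambda$. Then $\psi=\varphi+\lambda$ is antisymmetric. Let $D(x,y,w)=\psi(xy)+\psi(yw)+\psi(wx)$. If $xyw$ is an edge, then $D(x,y,w)=3\psi(xy)+3f(xyw)=0$. For an arbitrary triple $xyw$, its three pairs have a common neighbor $u$ because $h=3$, and so
\[
D(x,y,w)=D(x,y,u)+D(y,w,u)+D(w,x,u)=0.
\]
Thus $\psi(xy)=g(y)-g(x)$ for some $g$. For each edge we get $f(xyw)=g(x)-2g(y)+g(w)=g(x)+g(y)+g(w)$. This completes the proof of~\eqref{eq:additive}.

Since $d_z=0$, we also have $\sum_ez(e)=0$. So~\eqref{eq:additive} gives $f(z)=0$, that is, $z\in\Lambda$. Let $C$ be a closed walk with ends $s$, and let $W,W'$ be walks from $s_0$ to $s$ and back. Then $[C]=[WCW']-[WW']$, where walks are concatenated along their common ends. Concatenating once more, we obtain $z=[W^+]-[W^-]$ for closed walks $W^\pm$ with ends $s_0$. Appending the same closed walk to both makes them long enough. In a closed walk with its last $k-1$ terms omitted, each vertex occurs as often as its degree divided by $k$. Hence $W^+$ and $W^-$ visit each vertex equally often.
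\end{proof}

\subsection{Removing Repetitions}

\begin{proof}[Proof of Lemma~\ref{lem:booster}]
Let $R=V(z)$. By Lemma~\ref{lem:blowup} and the remark after it, it suffices to build a finite booster satisfying (i) in $\Gamma^\infty$, where $(\Gamma,U)$ is extendable and $\Gamma[R]=G[R]$. A \emph{fresh} vertex is a clone that has not been used before. Any two $(k-1)$-sets that project injectively have a fresh common neighbor.

\emph{Squares.} We write
\[
(v-w)(S-S')=vS-vS'-wS+wS'.
\]
This signed graph is a \emph{square} if $v\ne w$, all four sets are edges, and $S=aT$, $S'=a'T$ with $a\ne a'$. Every square has a booster, as follows. Order $T$, and extend it greedily by fresh vertices to a walk $TQYY'$ in the intersection of the links of $v$ and $w$, where $Q,Y,Y'$ are $(k-1)$-tuples. Take the two strands
\begin{align*}
\cP_1^+&=\{aTvQ,\ YwY'\},&\cP_1^-&=\{aTwQ,\ YvY'\},\\
\cP_2^+&=\{a'TwQ,\ YvY'\},&\cP_2^-&=\{a'TvQ,\ YwY'\}.
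\end{align*}
The positive states cover $vS$ and $wS'$, and the negative states cover $wS$ and $vS'$. In addition, both cover once each edge formed by $v$ or $w$ and $k-1$ consecutive terms of $TQ$ or of $YY'$. These additional edges form the booster. Each contains a fresh vertex and has its old vertices in $vT$ or in $wT$.

\emph{Ladders.} Let $vS$ and $vS'$ be distinct edges. The link in $\Gamma$ of the projection of $v$ forms an extendable pair with the other vertices of $U$. By Lemma~\ref{lem:walk}, the link of $v$ thus contains a walk $S\,u_1\dots u_b\,S'$ with $b\ge k$ and with the $u_i$ fresh and distinct. We call its sequence of edges $S=S_0,S_1,\dots,S_q=S'$ a \emph{ladder} at $v$. The $S_i$ are distinct, and consecutive ones share $k-2$ vertices. Each inner $S_i$ contains a fresh vertex and has its old vertices in $S$ or in $S'$.

We now reduce $z$ to zero by a sequence of operations. Each operation subtracts several balanced signed graphs, called \emph{moves}, from the current \emph{remainder}. It will obey the following rule.
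\begin{quote}
$(*)$ Every edge in the moves of the operation is of one of two kinds. Either it is in the remainder and occurs exactly once, with the same sign as there, or it contains a vertex that was fresh at the start of the operation and occurs at most once with each sign.
\end{quote}
In particular, the remainder is always a balanced signed graph.

\emph{Stage 1: leaving $R$.} Treat the vertices $v\in R$ in turn. While $v$ lies in an edge of the remainder, it lies in a positive edge $vS$ and a negative edge $vS'$. Take a ladder $S_0,\dots,S_q$ at $v$ from $S$ to $S'$, and a fresh common neighbor $w_i$ of $S_{i-1}$ and $S_i$ for each $i$. Subtract the squares $(v-w_i)(S_{i-1}-S_i)$. This operation obeys $(*)$. It removes two edges at $v$ from the remainder, and adds none at $v$ or at a vertex treated earlier. So we reach a remainder that avoids $R$.

\emph{Stage 2: canceling the projection.} Apply Lemma~\ref{lem:lattice} to the projection of the remainder onto $\Gamma[U]$. For each $u\in U$, take as many fresh clones as $W^+$ has visits to $u$. Assign these clones bijectively to the visits of $W^+$, and also to those of $W^-$, in the same way on the ends. We obtain interchangeable paths $P^+$ and $P^-$. Subtract the move $[P^+]-[P^-]$. The common edges of the two paths form a booster for this move, with a single strand. The new remainder $z'$ projects to zero.

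\emph{Stage 3: exchanging clones.} Pair each positive edge $e$ of $z'$ with a negative edge $e'$ having the same projection. For each pair, choose an edge $e^*$ with this projection whose vertices are all fresh. Pass from $e$ to $e^*$ and then to $e'$ by exchanging one clone at a time, treating the classes in the same order in both halves. The intermediate edges are distinct and contain fresh vertices. This writes $z'$ as a sum of terms $uS-u'S$, where $u\ne u'$ are in the same class.

Draw an arc $u\to u'$ for each term. Since $z'$ is balanced, every vertex has equal indegree and outdegree, so the arcs split into directed cycles. Consider one such cycle $u_1\to\dots\to u_q\to u_{q+1}=u_1$, with terms $u_iS_i-u_{i+1}S_i$. All the $u_i$ have the same link. Choose in it a set $S^*$ of fresh vertices. Then
\[
\sum_{i=1}^q(u_iS_i-u_{i+1}S_i)=\sum_{i=1}^q(u_i-u_{i+1})(S_i-S^*).
\]
A ladder at $u_i$ from $S_i$ to $S^*$ is also a ladder at $u_{i+1}$, so it writes the $i$-th summand on the right as a telescoping sum of squares. Subtract all these squares, for all directed cycles, in one operation. Each intermediate edge, each edge $u_iS^*$, and each edge arising from an inner set of a ladder occurs once with each sign. Hence $(*)$ holds, and the remainder is now zero.

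\emph{Assembling the booster.} We have written $z$ as a sum of moves. By $(*)$, an edge of $z$ occurs in exactly one move, with its own sign. Any other edge of a move occurs exactly once with each sign. Indeed, it either cancels within the operation that introduces it, or enters the remainder and is removed once later. Let $B_0$ be the set of these other edges. The positive parts of the moves then partition $B_0\cup z^+$, and the negative parts partition $B_0\cup z^-$.

Give each square a booster on its own fresh vertices. These boosters and the one from Stage 2 are edge-disjoint from each other and from all moves. Their union with $B_0$, equipped with all their strands, is a booster for $z$. Every edge we introduced contains a clone. It also either avoids $R$ or has its old vertices inside one earlier edge, so (i) follows by induction.
\end{proof}

\section{Nibble for Long Paths}\label{s:nibble}

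We first record how to correct the degrees of an edge weighting.

\begin{lem}\label{lem:correct}
Let $H$ be a $k$-graph on a set $W\subseteq V$ with $|W|\ge n/2$, in which the links of any two vertices share at least $\zeta n^{k-1}$ sets. For every $a\colon W\to\mathbb R$, there is $z\colon H\to\mathbb R$ with $d_z=a$ and $\|z\|_\infty=O_\zeta(\|a\|_\infty n^{1-k})$.
\end{lem}
\begin{proof}
Since $|H|=\Omega(\zeta n^k)$, subtracting the degrees of a constant weighting reduces to the case $\sum_va(v)=0$. Then $a=\sum_{u\ne v}a(u)(\one_u-\one_v)/|W|$. The vector $\one_u-\one_v$ is the degree vector of the average of $uS-vS$ over the sets $S$ in both links. Each edge is involved for at most $2k|W|$ ordered pairs $(u,v)$, which gives the bound.
\end{proof}

In the next lemma, path systems $\cQ_1,\dots,\cQ_t$ \emph{cover} an edge if it lies in one of their paths. They \emph{cover} a pair $(c,v)$ if $v$ is a vertex of $\cQ_c$.

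\begin{lem}\label{lem:nibble}
Let $1/n\ll1/\ell\ll\eps\ll\eta,1/k$. Let $H$ be an $(\eta/2)$-linked $k$-graph on $V$, and let $y\colon H\to[1/4,1]$. Let $W_1,\dots,W_t\subseteq V$ have size at least $(1-\eps)n$. Suppose each vertex $v$ lies in $t_v\ge(1-\eps)t$ of these sets and $d_y(v)=kt_v$. Let $\cZ$ be a family of at most $n^{k+1}$ subsets of
\[
\{e\in H:y(e)=1\}\cup\{(c,v):v\in W_c\},
\]
each of size at most $n$. Then there are edge-disjoint systems $\cQ_c$ of $\ell$-vertex paths in $H[W_c]$ such that
\begin{enumerate}
\item[(i)] every $Z\in\cZ$ has at most $2kn/\ell$ uncovered elements, and
\item[(ii)] every $(k-1)$-set forms an end of at most $n/\ell$ of the paths.
\end{enumerate}
\end{lem}
\begin{proof}
Note that $t=\Theta(n^{k-1})$. We first find weightings $x_c$ of $H[W_c]$ with
\begin{equation}\label{eq:frac}
x_c(e)=\Theta(n^{1-k}),\qquad d_{x_c}(v)=k\ \text{ for }v\in W_c,\qquad\sum_cx_c=y.
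\end{equation}
An edge $e$ lies in $t_e=(1-O(\eps))t$ of the sets $W_c$. Put $x'_c(e)=y(e)/t_e$ for $e\in H[W_c]$. For $v\in W_c$, the error $a_c(v)=k-d_{x'_c}(v)$ is $O(\eps)$, and $\sum_{c:\,v\in W_c}a_c(v)=kt_v-d_y(v)=0$. For $c\ne c'$, Lemma~\ref{lem:correct} gives weightings $z_{cc'}=-z_{c'c}$ of $H[W_c\cap W_{c'}]$ with degrees $(a_c(v)-a_{c'}(v))/t_v$ and entries $O(\eps n^{1-k}/t)$. Then $x_c=x'_c+\sum_{c'\ne c}z_{cc'}$ satisfies~\eqref{eq:frac}.

Next we generate paths by a stationary random walk, as in~\cite{GGJKO}. For a $(k-1)$-set $S\subseteq W_c$, let $x_c(S)=\sum_{e\supseteq S}x_c(e)=\Theta(n^{2-k})$. Given a walk $v_1\dots v_\ell$ in $H[W_c]$, write $e_i=\{v_i,\dots,v_{i+k-1}\}$ and $S_i=\{v_i,\dots,v_{i+k-2}\}$. Give the walk the weight
\[
\frac{x_c(e_1)}{k!\,\ell}\prod_{i=2}^{\ell-k+1}\frac{x_c(e_i)}{x_c(S_i)}=\Theta_\ell(n^{1-\ell}).
\]
This weight is invariant under reversal. Summing over vertices from both ends, we find that the walks with a given ordered edge $e$ at a given position have total weight $x_c(e)/(k!\,\ell)$. Hence those with a given vertex at a given position have total weight $1/\ell$. Conditioned on either event, each other position takes any given value with probability $O(1/n)$. In particular, the walk is then a path with probability $1-O_\ell(1/n)$.

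Form an auxiliary $(2\ell-k+1)$-graph whose vertices are the edges of $H$ and the pairs $(c,v)$ with $v\in W_c$. Each $\ell$-vertex path $P$ in $H[W_c]$ gives a hyperedge, consisting of the edges of $P$ and the pairs $(c,v)$ with $v\in V(P)$. Its weight is the sum of the weights of $P$ and its reversal. By the previous paragraph, up to a factor $1-O_\ell(1/n)$, each pair $(c,v)$ has load $1$ and each edge $e$ has load $(1-(k-1)/\ell)y(e)$. Any two auxiliary vertices have joint load $O_\ell(1/n)$; for $e$ and $(c,v)$, this holds because the joint load is at most $x_c(e)$. So Theorem~\ref{thm:EGJ} applies with $N=n^\ell$ and $N^\sigma=\sqrt n$. A matching corresponds to edge-disjoint path systems $\cQ_c$.

For $Z\in\cZ$ and $1\le j\le2\ell$, track the set of hyperedges that meet $Z$ at least $j$ times, provided its weight is at least $\sqrt n$. All elements of $Z$ have load at least $1-k/\ell$. Summing over $j$, the matching covers at least $(1-o(1))(1-k/\ell)|Z|-2\ell\sqrt n$ elements of $Z$, which proves (i). For each $(k-1)$-set $S$, also track the hyperedges whose path has $S$ as an end. Their weight is $(1-o(1))\frac{2}{k\ell}\sum_{e\supseteq S}y(e)$, which lies between $\sqrt n$ and $2n/(3\ell)$. This proves (ii).
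\end{proof}

\section{Proof of Theorem~\ref{thm:linked}}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{thm:linked}]
Choose $1/n\ll1/\ell\ll\alpha\ll\beta\ll p\ll\eta,1/k$. There are $t=r/k=\Theta(n^{k-1})$ colors.

\medskip\noindent\textbf{Step 1: reserves.}
Choose disjoint $X_1,\dots,X_4\subseteq G$ by placing each edge independently in each $X_i$ with probability $p$. Let $X$ be their union. Obtain $L_0$ from $X$ by deleting each edge of $X_4$ independently with probability $1/2$. For each color $c$, let $U_c$ contain each vertex independently with probability $\alpha$. With high probability the following hold.
\begin{enumerate}
\item[(R1)] $X$ is $5p$-sparse, $d_{X\setminus L_0}(v)=d_{X_4}(v)/2+o(n^{k-1})$ for every $v$, and the links in $X_4$ of any two vertices share at least $p^3n^{k-1}$ sets.
\item[(R2)] Each $U_c$ has size at most $2\alpha n$. Each vertex is in at most $2\alpha t$ of these sets, and each $k$-set is contained in at least $\alpha^kt/2$ of them.
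\item[(R3)] Each vertex has at least $p^{2k}n^{2k-2}$ slots with empty form in $X_1$ and full form in $X_2$.
\item[(R4)] For every color $c$ and all disjoint ordered $(k-1)$-sets $s,s'$, at least $\alpha^{2m_0}n^b$ of the connectors in Corollary~\ref{cor:connect} have their edges in $X_3$ and their inner vertices in $U_c$.
\end{enumerate}
The first two properties follow from Chernoff's bound. In the last two, the expected counts are at least twice the stated ones, and McDiarmid's inequality applies. Indeed, consider a count of configurations with $b$ non-root vertices. There are $O(n^j)$ relevant random choices that involve $j\ge1$ non-root vertices, and each affects the count by $O(n^{b-j})$. So the squared effects sum to $O(n^{2b-1})$.

For each color $c$ in turn, we also sample $\lfloor\beta n\rfloor$ independent uniform sequences from $V^{2k-2}$. We keep a sequence if it is a path in $X_1$, shares no edge with a sequence kept earlier, and shares no vertex with $U_c$ or with a sequence kept earlier for $c$. The kept sequences are the \emph{spare slots} of color $c$. A spare slot \emph{suits} $v$ if it is a $v$-slot whose full form lies in $X_2$. For a $(k-1)$-set $S$, let $\cC_S$ be the set of colors with a spare slot containing $S$. With high probability:
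\begin{enumerate}
\item[(R5)] For all $c$ and $v$, at least $\beta^2n$ spare slots of color $c$ suit $v$.
\item[(R6)] For all $S$ and $v$, we have $|\cC_S|=O(\beta n)$, and $v\in U_c$ for at most $\alpha n$ colors $c\in\cC_S$.
\end{enumerate}
For (R5), the disjointness conditions exclude only $O(\beta n^{2k-2})$ sequences at any time. By (R3), each sample is thus kept and suits $v$ with probability at least $p^{2k}/2$, whatever the earlier samples were. For (R6), each color independently has a sample containing $S$ with probability $O(\beta n^{2-k})$, and the samples are independent of the sets $U_c$. Chernoff's bound gives both claims.

Fix an outcome satisfying (R1)--(R6). By (R6), each vertex is in $O(\beta n^{k-1})$ spare slots. For each color, choose two of its spare slots at random and call them \emph{terminal}. By (R5) and (R6), each $(k-1)$-set lies in $O_\beta(1)$ terminal slots in expectation. So we may assume that each lies in at most $\sqrt n$ of them.

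Apply Theorem~\ref{thm:omni} to obtain an $O(p)$-sparse omni-absorber $A$ for $(X,L_0)$. Until Step 5, we keep its strands in states that decompose $A\cup L_0$. Thus an edge of $L_0$ may for now be used both by a strand and elsewhere. Each vertex lies in $O(pn^{k-1})$ strands.

\medskip\noindent\textbf{Step 2: one path for each color.}
Assign colors to the strands greedily. We require each strand of color $c$ to avoid the vertices of $U_c$, of the spare slots of $c$, and of the other strands of $c$. We also allow at most $\sqrt p\,n$ strands per color. At each step these conditions rule out $O(\sqrt p\,n^{k-1})<t$ colors, so the assignment succeeds.

For each color, list the paths of its strands and its spare slots, beginning and ending with the terminal slots. Join consecutive paths by connectors. The ends of all these paths form an $O(p)$-sparse multiset, since each edge of $A\cup X$ is the first or last edge of $O(1)$ of them. Apply Lemma~\ref{lem:embed} with $\theta=\Theta(\sqrt p)$, with $Z=A\cup X$, and with colors as labels. For color $c$, forbid $U_c$ and the vertices of its paths. We obtain a path $P_c$ that avoids $U_c$ and has $O(\sqrt p\,n)$ vertices. The edges of all the connectors form an $O(\sqrt p)$-sparse $k$-graph $J$.

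\medskip\noindent\textbf{Step 3: nibble.}
Put
\[
W_c=V\setminus(V(P_c)\cup U_c),\qquad H_0=G\setminus(A\cup J\cup X),\qquad H=H_0\cup X_4,
\]
and let $t_v$ be the number of sets $W_c$ that contain $v$. Then $H$ is $(\eta/2)$-linked, and $|W_c|\ge(1-\eps)n$ and $t_v\ge(1-\eps)t$ for $\eps=p^{1/3}$.

Counted with multiplicity, the paths $P_c$ consist of $A$, $L_0$, $J$, and the spare slots. Every vertex of $P_c$ outside its terminal slots has degree $k$ in $P_c$. Hence
\[
k\,|\{c:v\in V(P_c)\}|=d_A(v)+d_{L_0}(v)+d_J(v)+O(\beta n^{k-1}).
\]
Since $G$ is $kt$-regular, (R1) and (R2) give
\[
kt_v=d_{H_0}(v)+d_{X_4}(v)/2+O(\beta n^{k-1}).
\]
Start with weight $1$ on $H_0$ and $1/2$ on $X_4$, and remove the error term by applying Lemma~\ref{lem:correct} to $X_4$. As $\beta\ll p$, we obtain $y\colon H\to[1/4,1]$ with $y=1$ on $H_0$ and $d_y(v)=kt_v$ for all $v$.

Apply Lemma~\ref{lem:nibble}, where $\cZ$ consists of the following sets:
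\begin{itemize}
\item $\{e\in H_0:e\supseteq S\}$, for each $(k-1)$-set $S$;
\item $\{(c,v):v\in W_c\}$, for each color $c$;
\item $\{(c,v):c\in\cC_S,\ v\in W_c\}$, for each $(k-1)$-set $S$ and each vertex $v$.
\end{itemize}
Let $\cQ_1,\dots,\cQ_t$ be the resulting path systems.

\medskip\noindent\textbf{Step 4: completing the cycles.}
The uncovered edges of $H_0$ form an $O(1/\ell)$-sparse $k$-graph. Greedily give each such edge $e$ a color $c$ with $e\subseteq U_c$, so that each color receives a matching of at most $n/\sqrt\ell$ edges. This is possible by (R2), because only $O(n^{k-1}/\sqrt\ell)$ colors are ruled out at each step.

Color $c$ now has the following vertex-disjoint paths: $P_c$, the paths of $\cQ_c$, and these single edges. Arrange them cyclically, and join consecutive ones by the connectors in (R4). The ends form an $O(1/\ell)$-sparse multiset, by Lemma~\ref{lem:nibble} and the choice of the terminal slots. Since $1/\ell\ll\alpha$, Lemma~\ref{lem:embed} applies with $\theta=\Theta(1/\sqrt\ell)$, with $Z=\emptyset$, and with colors as labels. For each color we forbid the vertices of its single edges. Each color now forms one cycle.

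Let $D_c$ be the set of vertices missed by the cycle of color $c$. By (R2), (R6), and the choice of $\cZ$,
\[
|D_c|\le3\alpha n\qquad\text{and}\qquad|\{c\in\cC_S:v\in D_c\}|\le2\alpha n\quad\text{for all $S$ and $v$.}
\]
For each $c$ and $v\in D_c$, independently choose a uniform spare slot of color $c$ that suits $v$. Consider the set consisting of this slot and the $k$ edges of its full form. By (R5), a given slot is chosen at most $3\alpha/\beta^2$ times in expectation. An edge $e$ can be used for $(c,v)$ only if $v\in e$ and $c\in\cC_{e\setminus\{v\}}$, and then by only one slot. So $e$ is used at most $2k\alpha/\beta^2$ times in expectation. By Lemma~\ref{lem:LLL}, all these sets can be chosen to be disjoint. Insert each missed vertex into its slot. Every color is now a Hamilton cycle.

\medskip\noindent\textbf{Step 5: absorption.}
Outside the strands, the $t$ cycles use each edge of $J\cup H_0$ exactly once. Their other edges outside the strands come from unfilled spare slots (in $X_1$), filled spare slots (in $X_2$), the connectors of Step 4 (in $X_3$), and the $\cQ_c$ (in $X_4$). These edges are all distinct. Call their set $X'$, and put $L=X\setminus X'$. Counting degrees in the $t$ cycles and in $G$, we find at every vertex that
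\[
d_A+d_{L_0}+d_J+d_{H_0}+d_{X'}=kt=d_A+d_L+d_J+d_{H_0}+d_{X'}.
\]
Hence $d_L=d_{L_0}$, and we may put the strands into states that decompose $A\cup L$. Each color remains a Hamilton cycle, and now every edge of $G$ is used exactly once.
\end{proof}

\section{Proof of Proposition~\ref{prop:sharp}}\label{s:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Suppose $k\ge4$, and let $n\equiv2\pmod{k!}$ be large. Split the vertices into halves $V_1$ and $V_2$, and let $G$ consist of the $k$-sets $e$ with $|e\cap V_1|\notin\{1,k-1\}$. The two excluded values are not consecutive, so $\delta(G)\ge n/2-k$. Moreover, $G$ is regular of degree $\binom{n-1}{k-1}-k\binom{n/2}{k-1}$, which is divisible by $k$ because $k!\mid n-2$. A cycle with an edge inside $V_2$ cannot leave $V_2$, so these edges lie in no Hamilton cycle.

For $k=3$ we adapt the construction of~\cite{PS}. Let $9\mid n$, and split the vertices into equal parts $V_1,V_2,V_3$. Let $G_0$ consist of the triples that do not meet all three parts. It is regular of degree $\binom{n-1}2-(n/3)^2\equiv1\pmod3$. Let $M$ be a perfect matching with one edge of each of the types $V_1V_1V_2$, $V_2V_2V_3$, and $V_3V_3V_1$, and with all other edges inside parts. Then $G=G_0\setminus M$ is regular of degree divisible by $3$, and $\delta(G)\ge2n/3-3$.

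Let $f(e)$ be $1$ on edges of type $V_1V_1V_2$, $-1$ on edges of type $V_1V_2V_2$, and $0$ otherwise. Let $\varphi(x,y)$ be $1$ on $V_1\times V_2$, $-1$ on $V_2\times V_1$, and $0$ otherwise. Checking the types shows that $f(xyw)\equiv\varphi(y,w)-\varphi(x,y)\pmod3$ for every ordering of every edge of $G_0$. Hence $f$ sums to $0$ modulo $3$ on each cycle. However, $f$ sums to $0$ on $G_0$ and to $1$ on $M$, so it sums to $-1$ on $G$. Thus $G$ has no decomposition into cycles.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BS} R.~F. Bailey and B.~Stevens. Hamiltonian decompositions of complete $k$-uniform hypergraphs. \emph{Discrete Math.} 310, 2010.

\bibitem{BF} D.~Bal and A.~Frieze. Packing tight Hamilton cycles in uniform hypergraphs. \emph{SIAM J. Discrete Math.} 26, 2012.

\bibitem{CGL} Y.~Cheng, S.~Glock, and A.~Lane. On the factorization of Dirac hypergraphs. arXiv:2611.27781, 2026.

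\bibitem{CKLOT} B.~Csaba, D.~K\"uhn, A.~Lo, D.~Osthus, and A.~Treglown. Proof of the 1-factorization and Hamilton decomposition conjectures. \emph{Mem. Amer. Math. Soc.} 244, 2016.

\bibitem{DKP} M.~Delcourt, T.~Kelly, and L.~Postle. Thresholds for $(n,q,2)$-Steiner systems via refined absorption. arXiv:2402.17858, 2024.

\bibitem{DKPabs} M.~Delcourt, T.~Kelly, and L.~Postle. A short proof of the existence of $K_q^r$-absorbers. arXiv:2412.09710, 2024.

\bibitem{DP} M.~Delcourt and L.~Postle. Refined absorption: a new proof of the Existence Conjecture. arXiv:2402.17855, 2024.

\bibitem{EGJ} S.~Ehard, S.~Glock, and F.~Joos. Pseudorandom hypergraph matchings. \emph{Combin. Probab. Comput.} 29, 2020.

\bibitem{EJ} S.~Ehard and F.~Joos. Decompositions of quasirandom hypergraphs into hypergraphs of bounded degree. arXiv:2011.05359, 2020.

\bibitem{Erd} P.~Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.} 2, 1964.

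\bibitem{FKL} A.~Frieze, M.~Krivelevich, and P.-S. Loh. Packing tight Hamilton cycles in 3-uniform hypergraphs. \emph{Random Structures Algorithms} 40, 2012.

\bibitem{GGJKO} S.~Glock, S.~Gould, F.~Joos, D.~K\"uhn, and D.~Osthus. Counting Hamilton cycles in Dirac hypergraphs. \emph{Combin. Probab. Comput.} 30, 2021.

\bibitem{HSS} B.~Haeupler, B.~Saha, and A.~Srinivasan. New constructive aspects of the Lov\'asz Local Lemma. \emph{J. ACM} 58, 2011.

\bibitem{JK} F.~Joos and M.~K\"uhn. Fractional cycle decompositions in hypergraphs. \emph{Random Structures Algorithms} 61, 2022.

\bibitem{JKS} F.~Joos, M.~K\"uhn, and B.~Sch\"ulke. Decomposing hypergraphs into cycle factors. arXiv:2104.06333, 2021.

\bibitem{Kee} P.~Keevash. The existence of designs. arXiv:1401.3665, 2014.

\bibitem{KO} D.~K\"uhn and D.~Osthus. Hamilton decompositions of regular expanders: applications. \emph{J. Combin. Theory Ser. B} 104, 2014.

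\bibitem{Lang} R.~Lang. Tiling dense hypergraphs. arXiv:2308.12281, 2023.

\bibitem{LPS} A.~Lo, S.~Piga, and N.~Sanhueza-Matamala. Cycle decompositions in $k$-uniform hypergraphs. \emph{J. Combin. Theory Ser. B} 167, 2024.

\bibitem{Mon} R.~Montgomery. Spanning trees in random graphs. \emph{Adv. Math.} 356, 2019.

\bibitem{PS} S.~Piga and N.~Sanhueza-Matamala. Cycle decompositions in 3-uniform hypergraphs. \emph{Combinatorica} 43, 2023.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi. An approximate Dirac-type theorem for $k$-uniform hypergraphs. \emph{Combinatorica} 28, 2008.

\end{thebibliography}

\end{document}
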